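# A converse to Barron's theorem: the approximation spaces of shallow neural networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize, in every dimension, the functions that one-hidden-layer ReLU$^k$ networks with $n$ neurons approximate in $L^2$ at rate $n^{-\alpha}$, $0<\alpha<k+1$, in the interior of a domain. They are exactly the functions whose ridgelet transform lies in weak $L^\tau$, where $1/\tau=\alpha+1/2$. The weights are unrestricted and no logarithm is lost. The main step is a Bernstein inequality for arbitrary shallow networks. As applications, we show that the exact rate in Barron's theorem is $n^{-1/2-1/(2d)}$, and that the exact shallow rate for classifiers with Barron-regular boundary is $n^{-1/(2d)}$.

## 1. Introduction

Fix integers $d\ge2$ and $k\ge0$, and let $\sigma(t)=t_+^k/k!$. Thus $k=0$ gives the Heaviside function and $k=1$ the ReLU. Let $\Sigma_n$ be the set of networks
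$$g(x)=\sum_{i=1}^n c_i\,\sigma(w_i\cdot x-b_i)$$
with arbitrary $c_i,w_i,b_i$. For a nonempty bounded open set $\Omega\subset\mathbb R^d$, put
$$E_n(f)=\inf_{g\in\Sigma_n}\|f-g\|_{L^2(\Omega)},\qquad 
\|f\|_{\mathcal A^\alpha_q(\Omega)}=\|f\|_{L^2(\Omega)}+\big\|(2^{i\alpha}E_{2^i}(f))_{i\ge0}\big\|_{\ell^q}.$$
Let $\mathcal B^s$ be the set of functions $\int e^{i\xi\cdot x}F(\xi)\,d\xi$ with $\int(1+|\xi|)^s|F(\xi)|\,d\xi\le1$.

Barron [1] proved that $E_n(f)=O(n^{-1/2})$ on $\mathcal B^1$. Caragea, Petersen and Voigtlaender [4] used this to approximate classifiers with Barron-regular boundary by networks with three hidden layers. They also showed that the various "Barron spaces" in use are different. Each of these spaces gives only a sufficient condition. The underlying question is: *exactly which functions satisfy $E_n(f)=O(n^{-\alpha})$?*

### Previous results

**Characterization.** For $d=1$ the answer is Petrushev's theorem on free-knot splines and Besov spaces [15]. For $d\ge2$ there are many sufficient conditions [1, 7, 13, 17, 18]. Candès [3] introduced the ridgelet spaces that appear below and proved direct estimates for approximation by ridgelets; see also [8].

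DeVore, Nowak, Parhi and Siegel [7] state that for $d\ge2$ there is "no known characterization of $\mathcal A^\alpha$ for any value of $\alpha>0$", and that they know no nontrivial necessary condition. The recent inverse theorems in [20, 21] assume nested quasi-uniform inner weights or a budget on the outer weights.

**The rate in Barron's theorem.** Makovoz [13] improved Barron's exponent to $\frac12+\frac1{2d}$. Siegel and Xu obtained $\frac12+\frac{2s-1}{2d}$ on $\mathcal B^s$ for $s=k+1$ [18], and $\frac12+\frac{2s-1}{2d+2}$ for general $s\ge\frac12$ below saturation [17]. Entropy arguments, going back to [1], show only that the exponent is at most $\frac12+\frac sd$. The sharp lower bounds of [18] concern the larger variation spaces. The case $k=1$, $s=2$ is recorded as open in [7]. For $s\le\frac12$ the exponent $s$ is known [2, 10].

### New results

Let $\psi$ be a real even Schwartz function with $\hat\psi$ supported in $\frac12\le|\lambda|\le2$ and $\sum_{j\in\mathbb Z}\hat\psi(2^{-j}\lambda)^2=1$ for $\lambda\neq0$. Let $Z=S^{d-1}\times\mathbb R$. For $z=(j,\theta,b)$ with $j\ge1$ and $(\theta,b)\in Z$, put
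$$\psi_z(x)=2^{j/2}\psi\big(2^j(\theta\cdot x-b)\big),\qquad Wf(z)=\int f\,\psi_z\,dx .$$
This is the dyadic ridgelet transform [3, 14]. Let $\nu$ be the measure equal to $2^{jd}\,d\theta\,db$ on level $j$, and let $\|\cdot\|_{\tau,q}$ be the Lorentz quasi-norm with respect to $\nu$.

**Theorem 1 (characterization).** *Let $0<\alpha<k+1$, $0<q\le\infty$ and $1/\tau=\alpha+1/2$.*

*(a) If $f\in L^2(\mathbb R^d)$ is supported in a fixed compact set, then $\|f\|_{\mathcal A^\alpha_q(\Omega)}\lesssim\|f\|_2+\|Wf\|_{\tau,q}$.*

*(b) If $\varphi\in C_c^\infty(\Omega)$, then $\|W(\varphi f)\|_{\tau,q}\lesssim\|f\|_{\mathcal A^\alpha_q(\Omega)}$ for all $f\in L^2(\Omega)$.*

Hence an arbitrary $f\in L^2(\Omega)$ lies in $\mathcal A^\alpha_q(\Omega')$ for all $\Omega'\Subset\Omega$ if and only if $W(\varphi f)\in L^{\tau,q}(\nu)$ for all $\varphi\in C_c^\infty(\Omega)$. For $f$ compactly supported in $\Omega$,
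$$E_n(f)=O(n^{-\alpha})\iff \nu\{|Wf|>\varepsilon\}=O(\varepsilon^{-\tau}).$$
Let $\mathcal Rf(\theta,b)$ denote the integral of $f$ over the hyperplane $\theta\cdot x=b$. Then $2^{j/2}Wf(j,\theta,\cdot)$ is the $j$th Littlewood–Paley piece of $\mathcal Rf(\theta,\cdot)$. So for the same $f$, the case $q=\tau$ reads
$$\sum_{n\ge1}\frac{(n^\alpha E_n(f))^\tau}{n}<\infty\iff\int_{S^{d-1}}\|\mathcal Rf(\theta,\cdot)\|^\tau_{B^{\alpha d+(d-1)/2}_{\tau,\tau}(\mathbb R)}\,d\theta<\infty .$$
This is the multivariate form of Petrushev's theorem. At Barron's exponent it says that $\sum_n n^{-1/2}E_n(f)<\infty$ if and only if $Wf\in L^1(\nu)$. The conditions do not depend on $k$.

The core of the paper is the following inequality.

**Theorem 2 (Bernstein inequality).** *Let $\varphi\in C_c^\infty(\Omega)$ and $0<\tau\le2$. For all $n\ge1$ and all $g\in\Sigma_n$,*
$$\|W(\varphi g)\|_{L^\tau(\nu)}\lesssim n^{1/\tau-1/2}\,\|g\|_{L^2(\Omega)}.$$

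It gives lower bounds that entropy arguments cannot reach.

**Theorem 3 (exact Barron rates).** *Let $s>0$ and $\alpha(s)=\min\{s,\ \frac12+\frac{2s-1}{2d}\}$. If $\alpha(s)\ne k+1$, then*
$$\sup_{f\in\mathcal B^s}E_n(f)\asymp n^{-\min\{\alpha(s),\,k+1\}}.$$

So Makovoz's exponent is optimal for Barron's class, and the rate asked about in [7] cannot be improved. Deep ReLU networks with $n$ parameters attain $n^{-1/2-s/d}$ up to logarithms [12]. Depth therefore strictly helps even on Barron's own class.

**Theorem 4 (classifiers).**

*(a) Let $\Omega=(-1,1)^d$, write $x=(y,t)\in\mathbb R^{d-1}\times\mathbb R$, and let $f_\gamma=\mathbf 1_{t\le\gamma(y)}$. Then $\sup_\gamma E_n(f_\gamma)\asymp n^{-1/(2d)}$, where $\gamma$ ranges over the real functions in $\mathcal B^1$ on $\mathbb R^{d-1}$.*

*(b) Suppose that near some point of $\Omega$, a measurable set $G$ is one side of a $C^\infty$ hypersurface with at least $r\ge1$ nonzero principal curvatures. Then $E_n(\mathbf 1_G)\gtrsim n^{-1/(2r)}$.*

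With three hidden layers, the class in (a) is approximated in $L^2$ at the dimension-free rate $n^{-1/4}$ [4]. Part (a) shows that one hidden layer suffers the full curse of dimensionality. For radial functions, lower bounds of the type in (b) are known [9].

**Scope.** All errors are measured in $L^2$, and constants depend on $d$. The characterization is an interior one. Behaviour at $\partial\Omega$ depends on the geometry of $\Omega$ [7] and is not treated. Theorem 2 fails up to the boundary (Remark 12).

**Method.** A network is an atomic measure $\mu$ on the space of hyperplanes. On a bounded domain, $g$ controls only a cone of frequencies of $\mu$, as in limited-angle tomography. We show that wherever $\mu$ is sparse at a finer scale, this cone controls all of $\mu$ (Lemma 8). We then show that $n$ atoms are rarely crowded (Lemma 9). The counting is in the spirit of [5], and the Jackson–Bernstein scheme is classical [6].

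**Conventions.** Implied constants may depend on $d$, $k$, fixed exponents, fixed sets and cutoffs, but never on $n$, the weights or a scale. Unless it is specified, $L$ is an arbitrarily large exponent. Outer weights may be complex, which changes nothing for real targets. We write $\langle f,u\rangle=\int fu$, $\hat f(\xi)=\int fe^{-i\xi\cdot x}$ and $B_r=\{|x|<r\}$. The letter $\vartheta$ denotes a smooth cutoff supported in the open unit ball of the space at hand and equal to $1$ on the ball of radius $\frac12$.

## 2. Ridgelet preliminaries

Define $\tilde\psi$ by $\hat{\tilde\psi}(\lambda)=\frac12(2\pi)^{1-d}|\lambda|^{d-1}\hat\psi(\lambda)$, and define $\tilde\psi_z$ and $\tilde W$ accordingly. Let $f_0=f-\sum_{j\ge1}\hat\psi(2^{-j}|D|)^2f$, which has spectrum in $|\xi|\le2$.

The Fourier transform of $\mathcal Rf(\theta,\cdot)$ is $\hat f(\lambda\theta)$. Plancherel's theorem in polar coordinates therefore gives, for compactly supported $f,u\in L^2$,
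$$\|Wf\|_{L^2(\nu)}+\|\tilde Wf\|_{L^2(\nu)}\lesssim\|f\|_2,\qquad \langle f,u\rangle=\langle f,u_0\rangle+\int Wf\,\tilde Wu\,d\nu. \tag{1}$$
Level $j$ involves only $\hat f$ on $2^{j-1}\le|\xi|\le2^{j+1}$. By duality, $F\mapsto\int F(z)\tilde\psi_z\,d\nu$ is bounded from $L^2(\nu)$ to $L^2(\Omega)$, and $f=f_0+\int Wf(z)\tilde\psi_z\,d\nu$ on $\Omega$.

If $f$ is supported in a fixed ball $B_\varrho$, then
$$|Wf|\lesssim\|f\|_2,\qquad |Wf(j,\theta,b)|\lesssim(2^j|b|)^{-L}\|f\|_2\quad\text{for }|b|\ge2\varrho. \tag{2}$$
So the part $|b|\ge2\varrho$ has norm $O(\|f\|_2)$ in every $L^\tau(\nu)$. The rest of level $j$ has measure $O(2^{jd})$. By Hölder's inequality,
$$\|\mathbf 1_{j\le J}Wf\|_{L^\tau(\nu)}\lesssim2^{Jd(1/\tau-1/2)}\|f\|_2\qquad(0<\tau\le2). \tag{3}$$

For $p,p'\in Z$ put $|p-p'|_\pm=\min(|p-p'|,|p+p'|)$. Let $\psi^{[l]}$ be the $l$th Schwartz primitive of $\psi$.

**Lemma 5.** *For $\varphi\in C_c^\infty(\mathbb R^d)$ and $z=(j,p_0)$,*
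$$|\partial_p^\gamma\mathcal R(\varphi\psi_z)(p)|\lesssim2^{j/2+j|\gamma|}\,(1+2^j|p-p_0|_\pm)^{-L}.$$
*The same holds with $\tilde\psi$ or $\psi^{[l]}$ in place of $\psi$.*

*Proof.* Write $p=(\theta,b)$ and $p_0=(\theta_0,b_0)$. Only bounded $b$ matter. Locally choose isometries $O_\theta:\mathbb R^{d-1}\to\theta^\perp$ depending smoothly on $\theta$. Then
$$\mathcal R(\varphi\psi_z)(p)=2^{j/2}\int\varphi(b\theta+O_\theta y)\,\psi\big(2^j(s+v\cdot y)\big)\,dy,$$
where $s=b\,\theta\cdot\theta_0-b_0$ and $v=O_\theta^T\theta_0$. We have $|p-p_0|_\pm\lesssim|s|+|v|$. Each derivative in $p$ produces integrals of the same form and a factor at most $2^j$. If $|s|\ge C|v|$, use the decay of $\psi$. Otherwise integrate by parts along $v$, gaining $(2^j|v|)^{-1}$ each time. ∎

## 3. Proof of the Bernstein inequality

By a partition of unity, a translation and a dyadic dilation, we may assume $\operatorname{supp}\varphi\subset B_1$ and $\Omega=B_8$. The finitely many levels lost in the dilation are covered by (3). Put $\kappa=2d+k+1$. By (1) and Hölder's inequality, it suffices to treat $\tau\le1/(4\kappa)$. Write $\|g\|=\|g\|_{L^2(B_8)}$.

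### 3.1 The parameter measure

Write each nonconstant neuron as $c_i\sigma(\theta_i\cdot x-b_i)$ with $p_i=(\theta_i,b_i)\in Z$. Put $\delta_0=1/(n+1)$. By the pigeonhole principle there is $r\in[7,8]$ such that no $|b_i|$ lies in $(r-\delta_0,r)$. Neurons with $|b_i|\ge r$ are polynomials of degree at most $k$ on $B_r$. Using only the other neurons, define
$$\mu=\tfrac12\sum_ic_i\big(\delta_{p_i}+(-1)^{k+1}\delta_{-p_i}\big),\qquad S=\{\pm p_i\}.$$
Then $\#S\le2n$, and $|b|\le r-\delta_0$ on $S$. Since $\sigma^{(k+1)}$ is the Dirac mass, every unit vector $e$ and every $u\in C_c^\infty(B_r)$ satisfy
$$\langle g,(-\partial_e)^{k+1}u\rangle=\int(\theta\cdot e)^{k+1}\mathcal Ru\,d\mu=2\int_{\theta\cdot e>0}(\theta\cdot e)^{k+1}\mathcal Ru\,d\mu. \tag{4}$$

Regard $Z$ as a subset of $\mathbb R^{d+1}$ with the maximum norm. Let $Q$ range over the dyadic cubes in $\mathbb R^{d+1}$ of side $\ell=\ell_Q\le1$, with centre $c_Q=(w_Q,b_Q)$. A *bump for $Q$* is a smooth $\chi$ supported in $3Q$ with $|\partial^\gamma\chi|\le\ell^{-|\gamma|}$ for $|\gamma|\le2d+2k+4$. Define
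$$A(Q)=\ell^{k+1/2}\sup\Big\{\Big|\int\chi\,d\mu\Big|:\chi\text{ is a bump for }Q\Big\}.$$
Call $Q$ *active* if $3Q$ meets $S$. Only active cubes have $A(Q)\neq0$, and there are $O(n)$ of them of each side length. Hence $\sum_QA(Q)^\tau<\infty$. Put
$$\mathcal T_L(Q)=\sum_{Q':\,\ell_{Q'}\le\ell_Q}\Big(\frac{\ell_{Q'}}{\ell_Q}\Big)^{1/2}\Big(1+\frac{|c_Q-c_{Q'}|}{\ell_Q}\Big)^{-L}A(Q').$$

**Lemma 6.** *Let $\ell=\ell_Q$. Suppose $\Phi$ is $C^{k+1}$ on the $5\ell$-neighbourhood of $S$, and there $|\partial^\gamma\Phi(p)|\le\ell^{-|\gamma|}(1+|p-c_Q|/\ell)^{-L}$ for $|\gamma|\le k+1$. Then $\ell^{k+1/2}|\int\Phi\,d\mu|\lesssim\mathcal T_L(Q)$.*

*Proof.* Mollify $\Phi$ at scale $\ell_i=2^{-i}\ell$, using a kernel supported in the unit ball whose moments of orders $1,\dots,k$ vanish. Call the result $\Phi_i$, and put $\Phi_{-1}=0$. On $S$ we have $\Phi=\sum_{i\ge0}(\Phi_i-\Phi_{i-1})$. By Taylor's theorem, for every $\gamma$ and every $p$ within $3\ell$ of $S$,
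$$|\partial^\gamma(\Phi_i-\Phi_{i-1})(p)|\lesssim2^{-i(k+1)}\ell_i^{-|\gamma|}(1+|p-c_Q|/\ell)^{-L}.$$
Split the $i$th term by a partition of unity into multiples of bumps for cubes of side $\ell_i$. The claim follows because $2^{-i(k+1)}(\ell/\ell_i)^{k+1/2}=2^{-i/2}$. ∎

### 3.2 Plates

Let $Q$ be active with $\ell$ small, so that $|w_Q|=1+O(\ell)$. Put $\theta_Q=w_Q/|w_Q|$ and use the coordinates $x=(b_Q+t)\theta_Q+y$ with $y\perp\theta_Q$. A *plate for $Q$* is a function
$$F(x)=\ell^{-1/2}(\partial_t^dV)(y,t/\ell)$$
supported in $B_r$, where $\|V\|_{H^{2d+1}}\le1$ and $V$ is supported in $\{|y|\le1,\ |t|\le C_0\}$. Here $C_0$ is a large constant depending only on $d$.

**Lemma 7.** *For any family with at most one plate $F_Q$ per cube, $\sum_Q|\langle g,F_Q\rangle|^2\lesssim\|g\|^2$.*

*Proof.* We prove the dual estimate $\|\sum\lambda_QF_Q\|_2^2\lesssim\sum|\lambda_Q|^2$. Group the cubes by $(\ell,w_Q)$, and let $G$ be the sum over one group, with common direction $\theta$. The numbers $b_Q/\ell$ in a group are distinct half-integers, so the corresponding translates of the functions $V$ have bounded overlap. With $\omega=\ell\,\theta\cdot\xi$ and $\xi^\perp=\xi-(\theta\cdot\xi)\theta$, this gives
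$$\int\frac{|\hat G|^2}{P}\,d\xi\lesssim\sum_{Q\text{ in the group}}|\lambda_Q|^2,\qquad P(\xi)=\frac{|\omega|^{2d}}{(1+|\xi^\perp|+|\omega|)^{4d+2}}.$$
By Cauchy–Schwarz, it suffices to bound the sum of $P(\xi)$ over all groups uniformly in $\xi\ne0$. We have
$$P(\xi)\le\min\{(\ell|\xi|)^{2d},(\ell|\xi|)^{-2}\}\,(1+|\xi^\perp|)^{-2d}.$$
For fixed $\ell$, the number of groups with $|\xi^\perp|\le2^i$ is $O\big(1+(2^i/(\ell|\xi|))^{d-1}\big)$. So the last factor sums to $O(1+(\ell|\xi|)^{1-d})$. The remaining sum over dyadic $\ell$ is bounded. ∎

### 3.3 Sparse parts of $\mu$ are visible

**Lemma 8.** *For each $L\ge0$ there is $C=C(d,k,L)\ge1$ with the following property. Let $0<\delta\le1$, and let $Q$ be active with $\ell\le\delta/C$ and $|b_Q|+2\delta\le r$. Suppose $S\cap3Q$ is covered by $N$ balls of radius $\ell/T$, where $T\ge1$. Then some plate $F$ for $Q$ satisfies*
$$A(Q)\le C\delta^{-C}\Big(T^\kappa|\langle g,F\rangle|+\frac NT\,\mathcal T_L(Q)\Big).$$

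*Proof.* Take a bump $\chi$ with $A(Q)\le2\ell^{k+1/2}|\int\chi\,d\mu|$.

*Step 1: thinning the bump.* Write $w=w_y+w_t\theta_Q$ with $w_y\perp\theta_Q$. If $w_t>0$, the hyperplane $w\cdot x=b$ has equation $t/\ell=\beta+a\cdot y$, where
$$(a,\beta)=\Lambda(w,b):=\ell^{-1}\big(-w_y/w_t,\ b/w_t-b_Q\big).$$
The map $\Lambda$ is a diffeomorphism from $Z\cap\{w_t>0\}$ onto $\mathbb R^d$. On that set write $\chi=w_t^k\,\chi_1\circ\Lambda$. Then $\chi_1$ is supported in a ball about $0$ of radius $O(1)$ and has $C^{2d+2k+4}$ norm $O(1)$.

The $\beta$-coordinates of $\Lambda(S\cap3Q)$ lie in $N$ intervals of length $O(1/T)$. Choose a smooth $\zeta(\beta)$ that equals $1$ on these intervals, is supported on a set of measure $O(N/T)$, and satisfies $|\zeta^{(l)}|\lesssim T^l$. Put $h=\chi_1\zeta$. Then
$$\int\chi\,d\mu=\int_{w_t>0}w_t^k\,h\circ\Lambda\,d\mu. \tag{5}$$
Let $(\eta,\omega)$ be dual to $(a,\beta)$. Integrating by parts in $a$ only, we get, for every $\gamma$,
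$$|\partial^\gamma\hat h(\eta,\omega)|\lesssim\frac NT\,(1+|\eta|)^{-2d-2k-4}. \tag{6}$$

*Step 2: an approximate Radon inversion with compact support.* Fix an integer $M\ge L+2k+4$ with $M\equiv d-1\pmod2$. Let $\mathfrak s$ be the convolution of $\operatorname{sign}(\omega)$ with an even Schwartz function of integral $1$ whose inverse Fourier transform is supported in $[-1/M,1/M]$. With $D_t=-i\partial_t$, the operator $\mathfrak s(D_t)^M$ is bounded on $L^2$ and enlarges supports by at most $1$. The function $\mathfrak q=(\mathfrak s\cdot\operatorname{sign})^M$ vanishes to order $M$ at $0$, and $1-\mathfrak q$ decays rapidly at infinity together with its derivatives.

Define
$$U(y,t)=(2\pi)^{1-d}\,\vartheta(y/\delta)\,D_t^{d-1}\mathfrak s(D_t)^M\int h(a,t-a\cdot y)\,da,\qquad u(x)=U(y,t/\ell).$$
Then $U$ is supported in $\{|y|\le\delta,\ |t|\le C_0\}$, so $u\in C_c^\infty(B_r)$. Moreover $(-\partial_t)^{k+1}U=\partial_t^dV$, where $V$ is supported in the same set and $\|V\|_{H^{2d+1}}\lesssim\delta^{-C}T^\kappa$. Hence
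$$\ell^{k+1/2}(-\partial_t)^{k+1}u\ \text{ is a plate for $Q$ times a scalar of size }O(\delta^{-C}T^\kappa). \tag{7}$$

Put $XU(a,\beta)=\int U(y,\beta+a\cdot y)\,dy$. Then $\mathcal Ru=w_t^{-1}\,XU\circ\Lambda$ on $Z\cap\{w_t>0\}$. The Fourier transform of $U$ in $t$ is
$$(2\pi)^{1-d}\,\vartheta(y/\delta)\,|\omega|^{d-1}\mathfrak q(\omega)\,\hat h(\omega y,\omega).$$
The substitution $\eta=\omega y$ now gives
$$\widehat{XU}=\mathfrak m\,\hat h,\qquad\mathfrak m(\eta,\omega)=\vartheta\Big(\frac\eta{\delta\omega}\Big)\mathfrak q(\omega).$$

*Step 3: the error.* Because $\mathfrak q$ vanishes to order $M$ at $0$, the function $\mathfrak m$ is $C^{M-1}$ with derivatives $O(\delta^{-C})$. Where $|\eta|<\delta|\omega|/2$, we have $1-\mathfrak m=1-\mathfrak q$. Elsewhere $1+|\eta|\gtrsim\delta(1+|\omega|)$. So for $|\gamma|\le M-1$,
$$|\partial^\gamma(1-\mathfrak m)|\lesssim\delta^{-C}(1+|\eta|)^{k+3}(1+|\omega|)^{-k-3}.$$
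Let $\mathfrak e=h-XU$, so that $\hat{\mathfrak e}=(1-\mathfrak m)\hat h$. By (6), the derivatives of $\hat{\mathfrak e}$ of order at most $M-1$, multiplied by $(1+|\eta|+|\omega|)^{k+1}$, have $L^1$ norm $O(\delta^{-C}N/T)$. Therefore
$$|\partial^\gamma\mathfrak e(v)|\lesssim\delta^{-C}\frac NT\,(1+|v|)^{1-M}\qquad(|\gamma|\le k+1).$$

Define $\Phi=w_t^k\,\mathfrak e\circ\Lambda$ for $w_t>0$, and $\Phi=0$ otherwise. On the part of the $5\ell$-neighbourhood of $S$ where $w_t>0$, we have:

- the derivatives of $\Lambda$ of order $l\ge1$ are $O(\ell^{-1}w_t^{-1-l})$;
- $w_t^{-1}\lesssim1+|\Lambda|$;
- $|p-c_Q|\lesssim\ell(1+|\Lambda(p)|)$.

The last bound is trivial if $\ell|\Lambda|\ge1$. Otherwise it holds because $p/|w|\in Z$ is within $O(\ell)$ of $p$ and has the same image under $\Lambda$, and the inverse of $\ell\Lambda|_Z$ is Lipschitz on the unit ball.

It follows that $\Phi$ is $C^{k+1}$ on this neighbourhood, including across $w_t=0$. It satisfies the hypothesis of Lemma 6 up to a factor $O(\delta^{-C}N/T)$. Finally, (4) and (5) give
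$$\int\chi\,d\mu=\tfrac12\langle g,(-\partial_t)^{k+1}u\rangle+\int\Phi\,d\mu .$$
Apply (7) to the first term and Lemma 6 to the second. ∎

A first consequence is a crude bound, valid however large the weights are. There is $K_0=K_0(d,k)\geq 0$ such that
$$A(Q)\lesssim n^{K_0}\|g\|\quad\text{for all }Q. \tag{8}$$
To see this, use Lemma 8 with $L=0$, $\delta=\delta_0/4$ and $N=2n$. It applies to every active cube of side at most some dyadic $\ell_1\asymp1/n$. Let $A^*<\infty$ be the supremum of $A$ over these cubes. For them $\mathcal T_0(Q)\lesssim nA^*$, so
$$A^*\le Cn^C\big(T^\kappa\|g\|+n^2T^{-1}A^*\big).$$
The choice $T=2Cn^{C+2}$ bounds $A^*$ by a power of $n$ times $\|g\|$. For larger cubes, a partition of unity at scale $\ell_1$ gives $A(Q)\lesssim n\,\ell_1^{-k-1/2}A^*$. This proves (8).

### 3.4 Counting

For every dyadic $\varrho>0$, choose a maximal $\varrho$-separated set $S_\varrho\subset S$ in such a way that $S_{2\varrho}\subset S_\varrho$. A point of $S_\varrho\setminus S_{2\varrho}$ is *born at scale $\varrho$*. Each point is born at most once.

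Fix a dyadic $H\ge4$ and $0<\varepsilon<1$. For each active $Q$, choose $p_Q\in S\cap3Q$. Call $Q$ *simple* if no $p\in S$ satisfies
$$\ell/(2H)<|p-p_Q|\le H\ell.$$
For dyadic $T\ge1$ put $N_Q(T)=\#(S_{\ell/T}\cap5Q)$. The set $S\cap3Q$ is covered by $N_Q(T)$ balls of radius $\ell/T$. Let $T_Q$ be the least dyadic $T\ge1$ with $N_Q(T)\le\varepsilon T$.

**Lemma 9.** *(a) There are $O_H(n)$ active cubes that are not simple. (b) Every family $\mathcal F$ of active cubes satisfies $\sum_{Q\in\mathcal F}T_Q^{1/2}\lesssim_\varepsilon\#\mathcal F+n$.*

*Proof.* (a) Let $p$ witness that $Q$ is not simple. The points of $S_{\ell/(8H)}$ nearest to $p$ and to $p_Q$ are distinct and at most $2H\ell$ apart. So they are not both in $S_{4H\ell}$. Hence some point within $2H\ell$ of $p_Q$ is born at a scale in $[\ell/(8H),2H\ell]$. Each point plays this role for $O_H(1)$ cubes.

(b) At most $C_1=6^{d+1}$ of the points counted by $N_Q(T)$ lie in $S_\ell$. The others are born at scales in $[\ell/T,\ell)$. Thus
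$$\sum_Q(N_Q(T)-C_1)_+\lesssim n\log T.$$
If $T\ge2C_1/\varepsilon$ and $T_Q=2T$, then $N_Q(T)-C_1\ge\varepsilon T/2$. So there are $O(n\log T/(\varepsilon T))$ such cubes. Multiply by $(2T)^{1/2}$ and sum over dyadic $T$. The remaining cubes have $T_Q=O(1/\varepsilon)$. ∎

For simple $Q$ with $H\ell\le1$, let $Q^+$ and $Q^-$ be the dyadic cubes of sides $H\ell$ and $\ell/H$ that contain $p_Q$.

**Lemma 10.** *With constants independent of $H$, we have $A(Q)\lesssim H^{-1/2}(A(Q^+)+A(Q^-))$, and the maps $Q\mapsto Q^\pm$ are $O(1)$-to-one.*

*Proof.* Let $\chi$ be a bump for $Q$, and let $P$ be its Taylor polynomial of degree $k$ at $p_Q$. Since $Q$ is simple, every $p\in S$ satisfies
$$\chi(p)=\vartheta\Big(\frac{p-p_Q}{H\ell}\Big)P(p)+\vartheta\Big(\frac{p-p_Q}{\ell/H}\Big)(\chi-P)(p).$$
The first term is $O(H^k)$ times a bump for $Q^+$. The second is $O(H^{-k-1})$ times a bump for $Q^-$. This gives the inequality.

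The cube $Q^-$ determines $\ell$ and locates $p_Q$ within $\ell/H$. The same is true of $Q^+$, because simplicity forces $S\cap Q^+$ to have diameter at most $\ell/H$. This bounds the multiplicities. ∎

### 3.5 Summation

Put $L_1=d(K_0+1)$ and $L_2=L_1+(d+2)/\tau$. Choose a dyadic $\ell_*\asymp n^{-1/d}$ with $\ell_*\le\frac12$, small enough for Lemma 8 with $L=L_2$ and $\delta=1$. We claim that
$$\sum_{\ell_Q\le\ell_*,\ |b_Q|\le2}A(Q)^\tau\lesssim n^{1-\tau/2}\|g\|^\tau. \tag{9}$$
Define
$$v(Q)=\Big(1+\frac{(|b_Q|-2)_+}{\ell_*}\Big)^{-L_1},\qquad Y=\sum_{\ell_Q\le\ell_*}\big(v(Q)A(Q)\big)^\tau<\infty .$$
It suffices to bound $Y$. The weight satisfies
$$v(Q)\le v(Q')\,(1+|c_Q-c_{Q'}|/\ell_*)^{L_1}. \tag{10}$$

Let $\mathcal F$ consist of the active cubes with $\ell\le\ell_*$ that are either not simple or have $\ell>\ell_*/H$. By Lemma 10 and (10), the cubes outside $\mathcal F$ contribute at most $CH^{-\tau/2}Y$ to $Y$, with $C$ independent of $H$. Fix $H$ so that this is at most $Y/2$. Then, by Lemma 9(a),
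$$Y\le2\sum_{Q\in\mathcal F}\big(v(Q)A(Q)\big)^\tau,\qquad\#\mathcal F\lesssim n.$$

If $|b_Q|>3$, then $v(Q)\lesssim n^{-K_0-1}$. By (8), these cubes of $\mathcal F$ contribute $O(n^{1-\tau}\|g\|^\tau)$.

Let $\mathcal F'$ be the rest of $\mathcal F$. For $Q\in\mathcal F'$, apply Lemma 8 with $\delta=1$ and $T=T_Q$ to obtain a plate $F_Q$. By (10),
$$v(Q)A(Q)\lesssim T_Q^\kappa|\langle g,F_Q\rangle|+\varepsilon\sum_{\ell_{Q'}\le\ell_Q}\Big(\frac{\ell_{Q'}}{\ell_Q}\Big)^{1/2}\Big(1+\frac{|c_Q-c_{Q'}|}{\ell_Q}\Big)^{-(d+2)/\tau}v(Q')A(Q').$$
Raise this to the power $\tau\le1$ and sum over $Q$. For fixed $Q'$, the $\tau$th powers of the kernel have a bounded sum over $Q$. Hence
$$Y\le Cn^{1-\tau}\|g\|^\tau+C\sum_{Q\in\mathcal F'}T_Q^{\kappa\tau}|\langle g,F_Q\rangle|^\tau+C\varepsilon^\tau Y,$$
with $C$ independent of $\varepsilon$. Fix $\varepsilon$ so that $C\varepsilon^\tau\le\frac12$.

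Since $\tau\le1/(4\kappa)$, we have $2\kappa\tau/(2-\tau)\le\frac12$. Hölder's inequality and Lemmas 9(b) and 7 then bound the middle sum by
$$\Big(\sum_{Q\in\mathcal F'}T_Q^{1/2}\Big)^{1-\tau/2}\Big(\sum_{Q\in\mathcal F'}|\langle g,F_Q\rangle|^2\Big)^{\tau/2}\lesssim n^{1-\tau/2}\|g\|^\tau .$$
This proves (9).

### 3.6 End of the proof

The levels with $2^{-j}>\ell_*$ are covered by (3). Let $z=(j,p_0)$, where $p_0=(e,b_0)$ and $\ell=2^{-j}\le\ell_*$. For a large integer $J$, put
$$u_z=\sum_{l=0}^{J-1}\binom{-k-1}{l}\,\ell^{k+1+l}\,(\partial_e^l\varphi)\,\psi_z^{[k+1+l]}.$$
By Leibniz's rule, $\varphi\psi_z-\partial_e^{k+1}u_z$ is a fixed linear combination of the functions $\ell^l(\partial_e^l\varphi)\psi_z^{[l]}$ with $J\le l\le J+k$. Its pairing with $g$ is $O(\ell^{J-1}(1+|b_0|)^{-J}\|g\|)$. For large $J$, this has $L^\tau(\nu)$ norm $O(\|g\|)$.

By (4), the remaining part of $W(\varphi g)(z)$ is $\pm\int(\theta\cdot e)^{k+1}\mathcal Ru_z\,d\mu$. The integrand vanishes for $|b|>1$. Extend it off $Z$ by $\theta=w/|w|$, and split it by a partition of unity at scale $\ell$. By Lemma 5, the integral is at most a constant times
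$$\sum_{\ell_Q=\ell,\ |b_Q|\le2}\big(1+|c_Q-p_0|_\pm/\ell\big)^{-L}A(Q).$$
Take $L\tau>d$, raise to the power $\tau$, integrate against $2^{jd}\,dp_0$, and sum over $j$. The result is bounded by a constant times the left side of (9). This proves Theorem 2. ∎

## 4. Proof of Theorem 1

Define $\tau_0<1$ by $1/\tau_0=k+3/2$. Then $\tau_0<\tau<2$.

### 4.1 The inverse estimate (b)

All norms of $f$ here are in $L^2(\Omega)$. For $i\ge0$, put $e_i=E_{2^i}(f)+2^{-i(k+1)}\|f\|$ and choose $g_i\in\Sigma_{2^i}$ with $\|f-g_i\|\le e_i$. Put $e_{-1}=\|f\|$ and $g_{-1}=0$. Theorem 2, applied to $g_i-g_{i-1}$, gives
$$\|W(\varphi g_N)\|_{\tau_0}^{\tau_0}\lesssim\sum_{i=0}^N\big(2^{i(k+1)}e_{i-1}\big)^{\tau_0}.$$
Also $\|W(\varphi(f-g_N))\|_2\lesssim e_N$ by (1). By Chebyshev's inequality, the decreasing rearrangement $F^*$ of $W(\varphi f)$ satisfies
$$2^{N/\tau}F^*(2^{N+1})\lesssim2^{N\alpha}e_N+\Big(\sum_{i=0}^N\big(2^{-(N-i)(k+1-\alpha)}\,2^{i\alpha}e_{i-1}\big)^{\tau_0}\Big)^{1/\tau_0}.$$
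Take $\ell^q$ norms in $N$ and use the discrete Hardy inequality. Together with $F^*\lesssim\|f\|$ from (2), this proves (b).

### 4.2 The direct estimate (a)

**Discretization.** Partition level $j$ into cells $I$ of diameter $O(2^{-j})$ with $\nu(I)\asymp1$. Put $a_I=\sup_I|Wf|$. We first show that
$$\|(a_I)\|_{\ell^{\tau,q}}\lesssim\|f\|_2+\|Wf\|_{\tau,q}, \tag{11}$$
and that this also holds for $\tau=q=\tau_0$. We use Peetre's maximal function argument.

For $z=(j,p)$ and $z'=(j',p')$, let
$$D(z,z')=2^{|j-j'|}\big(1+2^{\min(j,j')}|p-p'|_\pm\big).$$
Then $D(z,z'')\le D(z,z')D(z',z'')$, and $\int D(z,z')^{-L}\,d\nu(z')\lesssim1$ for $L>d$.

Take $\varphi\in C_c^\infty$ equal to $1$ on the fixed compact set. If $j\le j'$, write
$$\langle\varphi\psi_z,\tilde\psi_{z'}\rangle=\int\mathcal R(\varphi\psi_z)(\theta',t)\,2^{j'/2}\tilde\psi\big(2^{j'}(t-b')\big)\,dt$$
and integrate by parts in $t$. Lemma 5 bounds the result by $O(D(z,z')^{-L})$. The case $j>j'$ is symmetric.

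All derivatives of $\varphi f_0$ are $O(\|f\|_2)$. Hence $|\langle f_0,\varphi\psi_z\rangle|\lesssim F_0(z):=\|f\|_2D(z,z_0)^{-L}$ for a fixed index $z_0$. Define the finite function
$$F^\sharp(z)=F_0(z)+\sup_{z'}|Wf(z')|\,D(z,z')^{-L}.$$
Apply (1) to $Wf(z')=\langle f,\varphi\psi_{z'}\rangle$ and use the submultiplicativity of $D$. This gives
$$F^\sharp(z)\lesssim F_0(z)+\int|Wf|\,D(z,\cdot)^{-L}d\nu\le F^\sharp(z)^{1-\tau_0}\Big(F_0(z)^{\tau_0}+\int|Wf|^{\tau_0}D(z,\cdot)^{-L\tau_0}d\nu\Big).$$
So $(F^\sharp)^{\tau_0}$ is bounded by a constant times the last bracket. For $L\tau_0>d$, the kernel $D^{-L\tau_0}$ acts boundedly on $L^1(\nu)$ and $L^\infty(\nu)$, and hence on $L^{\tau/\tau_0,\,q/\tau_0}(\nu)$. Since $a_I\lesssim\inf_IF^\sharp$, (11) follows.

**One cell.** Put $f_I=\int_IWf(z)\tilde\psi_z\,d\nu$. We claim that for all $m\ge0$,
$$E_m(f_I)\lesssim a_I(1+m)^{-k-1},\qquad E_m(f_0)\lesssim\|f\|_2(1+m)^{-k-1}. \tag{12}$$
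We use two elementary facts.

- **(S)** Let $h\in C^{k+1}(\mathbb R)$ be supported in an interval of length $O(1)$. Its spline quasi-interpolant of degree $k$ and mesh $1/m$ is a combination of $O(m)$ translates of $\sigma$. The error is supported in an interval of length $O(1)$ and is uniformly $O(m^{-k-1}\|h\|_{C^{k+1}})$ [6].
- **(A)** If $E_m(u_i)\le i^{-2k-4}(1+m)^{-k-1}$ for all $i\ge1$ and $m\ge0$, then $E_m(\sum_i u_i)\lesssim(1+m)^{-k-1}$. To see this, give $\lfloor m/(2i^2)\rfloor$ neurons to $u_i$.

For $f_0$, multiply by a cutoff equal to $1$ on $\Omega$ and expand in a Fourier series. The coefficients decay rapidly, so (S) and (A) apply.

For $f_I$, note that for $x\in\Omega$, the function $(w,c)\mapsto\tilde\psi(w\cdot x-c)$ has spectrum in a fixed compact subset of $\mathbb R^{d+1}$. By the sampling theorem, there are a fixed lattice $\Gamma$ and a fixed Schwartz function $\Theta$ such that
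$$\tilde\psi(w\cdot x-c)=\sum_{l\in\Gamma}\Theta\big((w,c)-(w_l,c_l)\big)\,\tilde\psi(w_l\cdot x-c_l),\qquad(w_l,c_l)=(w_0,c_0)+l,$$
for every base point $(w_0,c_0)$. As $(j,\theta,b)$ ranges over $I$, the points $2^j(\theta,b)$ stay within $O(1)$ of one of them, which we take as the base point. So on $\Omega$,
$$f_I=2^{j/2}\sum_{l\in\Gamma}\gamma_l\,\tilde\psi(w_l\cdot x-c_l),\qquad|\gamma_l|\lesssim a_I(1+|l|)^{-L}.$$

Split $\tilde\psi$ into pieces supported in $[i-1,i+1]$, $i\in\mathbb Z$, whose $C^{k+1}$ norms decay rapidly in $i$. Apply (S) to each piece. A bounded profile supported in an interval of length $O(1)$, composed with $w_l\cdot x-c_l$, has $L^2(\Omega)$ norm $O((1+|w_l|)^{-1/2})$. Moreover $2^{j/2}(1+|w_l|)^{-1/2}\lesssim(1+|l|)^{1/2}$. Now (A) gives (12).

**Adding the cells.** Let $a_1\ge a_2\ge\dots$ be the rearrangement of $(a_I)$. We claim that
$$E_{Cn}(f)\lesssim n^{-k-1}\Big(\|f\|_2+\Big(\sum_{i\le n}a_i^{\tau_0}\Big)^{1/\tau_0}\Big)+\Big(\sum_{i>n}a_i^2\Big)^{1/2}. \tag{13}$$
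We make the errors orthogonal by unbiased random sampling, combining Maurey's method with multilevel debiasing [1, 16].

Define $\varepsilon$ by $n\varepsilon^{\tau_0}=\sum_{i\le n}a_i^{\tau_0}$. Then $\varepsilon\ge a_n$, and we may assume $\varepsilon>0$. By the synthesis bound after (1), the cells with $a_I\le\varepsilon$ contribute a function whose squared norm is $O(n\varepsilon^2+\sum_{i>n}a_i^2)$.

For each other cell, (12) lets us write $f_I=\sum_{l\ge0}g_{I,l}$ with $g_{I,l}\in\Sigma_{2^{l+1}}$ and $\|g_{I,l}\|\lesssim a_I2^{-l(k+1)}$. Keep the term $g_{I,l}/\pi_{I,l}$ independently with probability
$$\pi_{I,l}=\min\{1,\ (a_I/\varepsilon)\,2^{-l/\tau_0}\}.$$
The resulting random network has mean $\sum_{a_I>\varepsilon}f_I$. Its expected number of neurons is at most
$$\sum_{I,l}2^{l+1}\pi_{I,l}\lesssim\sum_{a_I>\varepsilon}(a_I/\varepsilon)^{\tau_0}\le n.$$
Its variance in $L^2(\Omega)$ is at most
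$$\sum_{\pi_{I,l}<1}\frac{\|g_{I,l}\|^2}{\pi_{I,l}}\lesssim\varepsilon^2\sum_{I,l}2^l\pi_{I,l}\lesssim n\varepsilon^2 .$$
By Markov's inequality, some realization has $O(n)$ neurons and error $O(\sqrt n\,\varepsilon)$. Adding an approximation of $f_0$ from (12) proves (13).

Finally, put $A_i=2^{i/\tau}a_{2^i}$. By (13),
$$2^{N\alpha}E_{C2^N}(f)\lesssim2^{-N(k+1-\alpha)}\|f\|_2+\Big(\sum_{i\le N}\big(2^{-(N-i)(k+1-\alpha)}A_i\big)^{\tau_0}\Big)^{1/\tau_0}+\Big(\sum_{i\ge N}\big(2^{-(i-N)\alpha}A_i\big)^2\Big)^{1/2}.$$
The discrete Hardy inequalities and (11) give (a). ∎

At the endpoint, (11) and (13) also give
$$E_n(f)\lesssim n^{-k-1}\big(\|f\|_2+\|Wf\|_{\tau_0}\big). \tag{14}$$

## 5. Applications

For $u\in L^2$ supported in a fixed compact subset of $\Omega$, put $\|u\|_*=\|u_0\|_2+\sup|\tilde Wu|$. By (1) and Theorem 2 with $\tau=1$,
$$|\langle g,u\rangle|\lesssim\sqrt n\,\|g\|_{L^2(\Omega)}\|u\|_*\qquad(g\in\Sigma_n). \tag{15}$$
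We will estimate $\|u\|_*$ using
$$\|u_0\|_2\lesssim\sup_{|\xi|\le2}|\hat u(\xi)|,\qquad|\tilde Wu(j,\theta,b)|\lesssim2^{-j/2}\int_{2^{j-1}\le|\lambda|\le2^{j+1}}|\hat u(\lambda\theta)|\,d\lambda. \tag{16}$$

### Proof of Theorem 3

**Lower bounds.** Fix a real nonzero $\varphi\in C_c^\infty(\Omega)$. For large $R$, choose $N$ directions $\theta_1,\dots,\theta_N$ in a small fixed cap that are $C/R$-separated, with $C$ a large constant. Any $1\le N\le cR^{d-1}$ is possible. Put
$$u(x)=\varphi(x)\sum_{i=1}^N\cos(R\,\theta_i\cdot x).$$
Its Fourier transform is a sum of translates of $\hat\varphi/2$ by $C$-separated points of the sphere $|\xi|=R$. Hence $\|u\|_2^2\asymp N$, the function $u/(C'NR^s)$ lies in $\mathcal B^s$ for a constant $C'$, and
$$|\hat u(\xi)|\lesssim\big(1+\big||\xi|-R\big|\big)^{-2}.$$
By (16), $\|u\|_*\lesssim R^{-1/2}$.

If $g\in\Sigma_n$ and $\|u-g\|\le\frac12\|u\|$, then (15) gives $N\lesssim\sqrt n\,N^{1/2}R^{-1/2}$, that is, $n\gtrsim NR$. So whenever $NR$ exceeds a large constant times $n$,
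$$\sup_{f\in\mathcal B^s}E_n(f)\gtrsim N^{-1/2}R^{-s}.$$
The choice $N=1$, $R\asymp n$ gives $n^{-s}$. The choice $N\asymp R^{d-1}$, $R\asymp n^{1/d}$ gives $n^{-1/2-(2s-1)/(2d)}$.

The saturation bound $n^{-k-1}$ is known [17]. On each segment parallel to the first axis in a cube inside $\Omega$, a network has at most $n+1$ polynomial pieces of degree at most $k$. If their lengths are $h_i$, its squared distance from $x_1^{k+1}$ is at least a constant times $\sum h_i^{2k+3}\gtrsim n^{-2k-2}$.

**Upper bounds.** Let $\varphi\in C_c^\infty(B_\varrho)$ equal $1$ on $\Omega$, and let $e_\xi(x)=e^{i\xi\cdot x}$. By (S), on $B_\varrho$ we have $E_n(e_\xi)\lesssim\min\{1,((1+|\xi|)/n)^{k+1}\}$. Theorem 1(b) then gives
$$\|W(\varphi e_\xi)\|_\tau\lesssim(1+|\xi|)^{1/\tau-1/2}\qquad(1\le\tau<2).$$
If $s\le\frac12$, take $1/\tau=s+\frac12$. Minkowski's inequality bounds $\|W(\varphi f)\|_\tau$ for $f\in\mathcal B^s$, and Theorem 1(a) gives the rate $n^{-s}$.

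Let $s>\frac12$. The $L^1(\nu)$ norm of level $j$ of $W(\varphi e_\xi)$ is $O(2^{j(1/2-s)}(1+|\xi|)^s)$. For $|\xi|\ge2^{j-2}$, this follows from the case $\tau=1$ above. For smaller $\xi$, it follows from the decay of $\hat\varphi$ and (2). Hence, for $f\in\mathcal B^s$,
$$\nu\{|W(\varphi f)|>\varepsilon,\ |b|\le2\varrho\}\lesssim\sum_j\min\{2^{jd},\ 2^{j(1/2-s)}/\varepsilon\}\lesssim\varepsilon^{-\tau},\qquad\frac1\tau=\alpha(s)+\frac12 .$$
The part $|b|>2\varrho$ is covered by (2). If $\alpha(s)<k+1$, apply Theorem 1(a) with $q=\infty$. If $\alpha(s)>k+1$, then $\tau<\tau_0$, so the bounded function $W(\varphi f)$ has bounded $L^{\tau_0}$ norm and (14) applies. ∎

**Remark 11 (smooth sigmoids).** For every $\epsilon>0$, the lower bound $n^{-\alpha(s)-\epsilon}$ also holds for logistic or tanh networks whose outer weights are at most $n^A$, with $A$ fixed.

Indeed, for every $k$, such a neuron satisfies $E_m\lesssim m^{-k-1}$ uniformly in its inner weights, by uniform spline approximation of the sigmoid on $\mathbb R$. Theorem 1(b), with $k$ large, gives $\|W(\varphi g)\|_\tau\lesssim n^{A+1/\tau}$ for each $\tau<1$. Interpolating with (1) and taking $\tau$ small yields (15) with $n^{1/2+\epsilon}$ in place of $\sqrt n$, provided $\|g\|$ is at least a fixed negative power of $n$. The argument above then applies.

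### Proof of Theorem 4

**Upper bound in (a).** Let $f=\varphi f_\gamma$, where $\varphi\in C_c^\infty(B_\varrho)$ equals $1$ on $\Omega$. Since $\gamma$ is $1$-Lipschitz, $\|f(\cdot+h)-f\|_2^2\lesssim|h|$. So level $j$ of $Wf$ has squared $L^2(\nu)$ norm $O(2^{-j})$, and
$$\nu\{|Wf|>\varepsilon,\ |b|\le2\varrho\}\lesssim\sum_j\min\{2^{jd},\ 2^{-j}\varepsilon^{-2}\}\lesssim\varepsilon^{-2d/(d+1)}.$$
Now use (2) and Theorem 1(a) with $\alpha=1/(2d)$.

**A common step for the lower bounds.** Suppose that for all large $R$ there are functions $\Delta$ and $u$, with $u$ supported in a fixed compact subset of the domain, such that
$$\|\Delta\|_2+\|u\|_2\lesssim R^{-1/2},\qquad|\langle\Delta,u\rangle|\gtrsim R^{-1},\qquad\|u\|_*\lesssim R^{-(m+1)/2}. \tag{17}$$
If $g\in\Sigma_{2n}$ and $\|\Delta-g\|\le cR^{-1/2}$ with $c$ small, then (15) gives $R^{-1}\lesssim\sqrt n\,R^{-1-m/2}$, that is, $n\gtrsim R^m$. Taking $R$ to be a large multiple of $n^{1/m}$, we obtain $E_{2n}(\Delta)\gtrsim n^{-1/(2m)}$.

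We also use the standard stationary phase bound [19, Ch. VIII]. If the Hessian of a smooth phase $\Psi$ in $m$ of the variables is nondegenerate on the compact support of a smooth amplitude, then the integral of the amplitude against $e^{iR\Psi}$ is $O(R^{-m/2})$. The bound is uniform over compact families.

**Lower bound in (a).** Put
$$\gamma_\pm(y)=\tfrac12|y|^2\pm\varepsilon R^{-1}\cos(Ry_1),\qquad 0<\varepsilon\le1.$$
A small fixed multiple of $\gamma_\pm$ agrees on the cube with a member of $\mathcal B^1$. Since $\Sigma_n$ is invariant under rescaling $t$, it suffices to treat $\gamma_\pm$ themselves. Let $\Delta=f_{\gamma_+}-f_{\gamma_-}$, so that $E_{2n}(\Delta)\le E_n(f_{\gamma_+})+E_n(f_{\gamma_-})$.

Choose $0\le\varphi\in C_c^\infty(\Omega)$ with $\varphi(0)>0$, and $\rho\in C_c^\infty((1,2))$ with $\int\rho=1$. Put
$$u(y,t)=\varphi(y,t)\,e^{iRy_1}\int\rho(\omega)\,e^{iR\omega(t-|y|^2/2)}\,d\omega .$$
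The first bound in (17) is clear. For the second,
$$R\langle\Delta,u\rangle=2\varepsilon\int\varphi(y,\tfrac12|y|^2)\,e^{iRy_1}\cos(Ry_1)\,dy+O(\varepsilon^2).$$
The integral tends to a positive limit as $R\to\infty$, so it suffices to fix $\varepsilon$ small.

For the third bound, integration by parts gives $|\hat u(\xi)|\lesssim(R+|\xi|)^{-L}$ unless $R/2\le\xi_d\le4R$ and $|\xi|\lesssim R$. By (16), we need only consider $2^j\asymp R$ and $|\theta_d|\gtrsim1$. There we use $|\tilde Wu(j,\theta,b)|\lesssim R^{-1/2}\sup|\mathcal Ru(\theta,\cdot)|$.

The relevant hyperplanes are $t=\beta+a\cdot y$ with $(a,\beta)$ bounded. The integral of $u$ over one of them is a bounded multiple of
$$\iint\rho(\omega)\,\varphi(y,\beta+a\cdot y)\,e^{iR\Psi}\,dy\,d\omega,\qquad\Psi=y_1+\omega\big(\beta+a\cdot y-\tfrac12|y|^2\big).$$
Where $|a-y|\le\frac14$, we have $|\nabla_y\Psi|\ge\frac12$. The Hessian determinant of $\Psi$ in the $d$ variables $(y,\omega)$ has modulus $\omega^{d-2}|a-y|^2$, which is bounded below where $|a-y|\ge\frac18$. So the integral is $O(R^{-d/2})$. This gives (17) with $m=d$.

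**Proof of (b).** After a rigid motion, $G$ is locally $\{t\le\gamma(y)\}$, where the Hessian of $\gamma$ in $r$ of the variables is nondegenerate. Work on a small neighbourhood $\Omega'\Subset\Omega$ of the boundary point, and put
$$\Delta(y,t)=\mathbf 1_G(y,t-1/R)-\mathbf 1_G(y,t).$$
Networks can be translated, so for large $R$ the error $E_{2n}(\Delta)$ on $\Omega'$ is at most twice the error $E_n(\mathbf 1_G)$ on $\Omega$.

Let $u=\varphi(y)\,v(R(t-\gamma(y)))$. Here $\varphi\ge0$ is a nonzero smooth function with small support, and $v\in C_c^\infty(\mathbb R)$ has $d$ vanishing moments and $\int_0^1v\ne0$. The first two bounds in (17) are immediate. Moreover, writing $\xi=(\xi',\xi_d)$,
$$\hat u(\xi)=R^{-1}\hat v(\xi_d/R)\int\varphi(y)\,e^{-i(\xi'\cdot y+\xi_d\gamma(y))}\,dy .$$
The integral is $O((1+|\xi|)^{-r/2})$ by stationary phase; this is Littman's estimate [11]. Also $|\hat v(\xi_d/R)|\lesssim\min\{1,|\xi|/R\}^d$. By (16), $\|u\|_*\lesssim R^{-(r+1)/2}$. So (17) holds with $m=r$. ∎

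**Remark 12 (the cutoff in Theorem 2 is necessary).** Let $\Omega$ be a ball, and let $g$ be a single neuron whose support in $\Omega$ is a cap of diameter $h$. Each $\tilde\psi_z$ has $L^2$ norm $O(h^{(d-1)/2})$ on this cap. By the reproducing formula, every compactly supported $L^2$ extension $f$ of $g|_\Omega$ satisfies
$$\|f\|_2+\|Wf\|_1\gtrsim h^{-(d-1)/2}\|g\|_{L^2(\Omega)}.$$
So the inequality fails up to the boundary even for $n=1$.
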